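# Edge universality in very sparse matrix completion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Keep each entry of an $n\times n$ rank-one matrix with probability $d/n$, where $d$ is fixed, and replace the other entries by zero. Bordenave, Coste and Nadakuditi proved that the spectrum, apart from at most one outlier, is asymptotically confined to a disc whose radius is the detection threshold. When this threshold is the Kesten–Stigum one, we determine the limit law of the eigenvalues on the boundary of the disc, at the scale $n^{-1/2}$ of their spacing. Around every non-real point, it is the edge process of the complex Ginibre ensemble, translated by an independent Gaussian variable.

In particular, edge universality holds for the directed Erdős–Rényi graph of any fixed mean degree $d>1$. It was previously known for degrees growing like a power of $n$. The proof follows the resolvent while the entries are revealed, stops just before the spectrum reaches the threshold, and shows that the remaining entries act as a Gaussian perturbation.

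## 1. Introduction

### 1.1. Setting and overview

Fix $d>1$, let $n$ be large, and let $P=\varphi\varphi^*$, where $\varphi$ is a unit vector of $\mathbb R^n$. The mask $M$ is an $n\times n$ matrix of independent Bernoulli$(d/n)$ variables, with no symmetry imposed. We also allow a multiplicative noise $W$, independent of $M$, whose entries are independent copies of a bounded real variable $w$ with $\mathbf Ew^2=1$. The observed matrix is
$$A=\frac nd\,P\odot W\odot M .$$
For $w=1$ this is the rank-one model of Bordenave, Coste and Nadakuditi [5]. If moreover $\varphi$ is constant, then $dA$ is the adjacency matrix of a directed Erdős–Rényi graph, loops included.

The main theorem of [5] separates the spectrum of $A$ into informative outliers and a noisy part, which lies in a disc up to an error $o(1)$. We study the boundary of this disc and answer two questions.

(i) How many eigenvalues sit at the detection threshold, and do they cross it?

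(ii) Is their joint law that of a Gaussian matrix, although a typical row of $A$ has only a bounded number of nonzero entries?

For an undirected graph of fixed mean degree, the extreme eigenvalues come from the vertices of largest degree [16], so the analogue of (ii) fails. For the non-symmetric matrix $A$, the answer is positive.

### 1.2. Informal statement of the main result

Consider the directed Erdős–Rényi graph with mean degree $d>1$, and a non-real point of the circle of radius $\sqrt d$.

(i) Near this point, the eigenvalues are distributed like those at the edge of a complex Ginibre matrix of size $n(1-1/d)$, scaled to have the same radius.

(ii) The position of the edge is itself random. It has a Gaussian fluctuation of the same order $n^{-1/2}$ as the spacing, independent of the Ginibre configuration.

The same holds for general $\varphi$ and $w$ under an amplitude condition, with explicit constants.

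### 1.3. Roadmap of the paper and auxiliary results

Section 2 contains the precise statement and Section 3 discusses the literature. The proof has three parts, which are assembled in Section 5.

Section 4 gives a dimension-free criterion for a Gaussian perturbation of a matrix pencil to have Ginibre edge statistics. Section 6 shows that a sparse perturbation with about $\sqrt n$ nonzero entries can be replaced by a Gaussian one. Section 7 checks the hypotheses of both results for the matrix from which these entries have been withheld.

The spectrum of that last matrix avoids the window under study. This is why the proof needs neither a local law nor a least singular value bound inside the spectrum.

### 1.4. Notation and convention

For vectors, $|\cdot|_p$ is the $\ell^p$ norm, $|\cdot|=|\cdot|_2$, and $\mathbf 1$ is the all-ones vector. For matrices, $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_4$ are the operator, Frobenius and Schatten-4 norms. The letter $G$ denotes a square matrix of independent standard complex Gaussian variables, of the size required by the context.

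The constants $C,c>0$ may change from line to line and do not depend on $n$. Point processes converge in law for the vague topology.

## 2. Detailed results

### 2.1. Main result

**Definitions 2.1** (detection parameters). Let $w_\infty$ be the essential supremum of $|w|$. Following [5], set
$$\rho=n|\varphi|_4^4,\qquad L=nw_\infty|\varphi|_\infty^2,\qquad \vartheta_1=\frac Ld,\qquad \vartheta_2=\sqrt{\frac\rho d}.$$

**Definitions 2.2** (edge parameters). Let $h_x=n\varphi(x)^2/\sqrt\rho$ and $m_k=\frac1n\sum_xh_x^k$, so that $m_2=1$. The *fluctuation parameter* and the *effective dimension* are
$$\gamma=\frac{m_4\,\mathbf Ew^4}{d},\qquad N=\frac{(1-\gamma)\,n}{m_4}.$$

Note that $\vartheta_1/\vartheta_2=w_\infty|h|_\infty/\sqrt d$, and therefore $\gamma\le(\vartheta_1/\vartheta_2)^2$.

The *Ginibre edge process* $\mathsf{Gin}$ is the determinantal process on $\mathbb C$ with kernel
$$\frac1{2\pi}\exp\Big(\zeta\bar\omega-\frac{|\zeta|^2+|\omega|^2}{2}\Big)\operatorname{erfc}\Big(\frac{\zeta+\bar\omega}{\sqrt2}\Big).$$
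It is the limit of the spectrum of $G-\sqrt m\,I$ as the size $m$ of $G$ grows [11], and it is determined by its correlation functions.

**Theorem 2.3.** *Fix $d$, the law of $w$, and $\theta\in(0,\pi)$. Assume that $\limsup_n\vartheta_1/\vartheta_2<1$ and that $\gamma\to\gamma_\infty$. Then the point process*
$$\Big\{\sqrt N\Big(\frac{\lambda}{\vartheta_2e^{\mathrm i\theta}}-1\Big):\ \lambda\text{ eigenvalue of }A\Big\}$$
*converges in law to $\mathsf{Gin}+\mathcal N$, where $\mathcal N$ is a real centered Gaussian variable of variance $\gamma_\infty/4$, independent of $\mathsf{Gin}$.*

The first assumption says that the threshold $\max(\vartheta_1,\vartheta_2)$ of [5] is the Kesten–Stigum threshold $\vartheta_2$. The second always holds along a subsequence. The weights need not be centered or have a density, and $d$ need not be large.

### 2.2. Erdős–Rényi graphs

For constant $\varphi$ and $w=1$, we have $\vartheta_1/\vartheta_2=d^{-1/2}$ and $\gamma=1/d$. The whole supercritical regime is therefore covered.

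**Corollary 2.4.** *Let $d>1$, and let $\lambda_1,\lambda_2,\dots$ be the eigenvalues of $M$, ordered by decreasing modulus. For every $\theta\in(0,\pi)$,*
$$\Big\{\sqrt{n(1-1/d)}\Big(\frac{\lambda_k}{\sqrt d\,e^{\mathrm i\theta}}-1\Big)\Big\}_k\ \Longrightarrow\ \mathsf{Gin}+\mathcal N,\qquad \operatorname{Var}\mathcal N=\frac1{4d}.$$
*Moreover, $\sqrt n\,(|\lambda_2|-\sqrt d)\to+\infty$ in probability.*

*Proof.* Only the last claim needs an argument. For any $x$, the number of points of $\mathsf{Gin}$ in $(x,x+1)\times(-y,y)$ has mean proportional to $y$, and its variance is at most its mean. So $\mathsf{Gin}+\mathcal N$ has points of arbitrarily large real part. The corresponding eigenvalues are non-real, so they come in conjugate pairs and have modulus at most $|\lambda_2|$. ∎

## 3. Related work

### 3.1. Non-Hermitian matrices of bounded degree

Upper bounds on the non-outlying eigenvalues were obtained in [5] by a trace method. Coste [8] obtained them through the characteristic polynomial, following [4]. Sah, Sahasrabudhe and Sawhney [21] proved that the empirical spectral distribution converges. The location of the spectral edge of directed Erdős–Rényi graphs is the subject of a recent paper by Coste and Zhu [9]. See [19] for the physics predictions and [2] for eigenvectors at logarithmic degree. To our knowledge, no limit for the local statistics at the edge was known at bounded degree.

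### 3.2. Universality

For dense matrices with independent entries, edge universality was proved by Tao and Vu [23] under moment matching, and by Cipolloni, Erdős and Schröder [7] without it. The closest result to ours is due to He [13], who treats directed Erdős–Rényi graphs with $d\ge n^c$.

In the Hermitian setting, Huang, McKenzie and Yau [15] proved edge universality for random regular graphs of fixed degree. A Gaussian shift of the edge appears for undirected Erdős–Rényi graphs of polynomially growing degree in [14].

### 3.3. Origin of the tools

Ginibre edge statistics for deformed matrices are proved in [17, 6], under different hypotheses on the deformation. Our Section 4 follows the route of Liu and Zhang [17] and of Maltsev and Osman [18]. This route combines the partial Schur decomposition of [10] with the duality formula of [12]. Section 6 is an invariance principle in the spirit of [20], combined with Girko's logarithmic potential.

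Stopping a graph process just before criticality and then sprinkling edges is a classical strategy for critical random graphs [1, 3]. Resolvents have been studied through martingales in [22]. The main new point here is that the Frobenius norm of the resolvent plays the role of the susceptibility. Together with four quartic statistics, it obeys a closed system of differential equations down to the critical window.

## 4. A Gaussian perturbation lemma

Consider a sequence of square pencils $Z(\zeta)=Z_0+\zeta Z_1$ of arbitrary sizes, with $Z_1$ invertible, and a positive sequence $\varepsilon\to0$. We assume that, on each fixed disc, $B=Z^{-1}$ is eventually well defined and satisfies uniformly
$$\operatorname{tr}B(\zeta)B(\omega)^*=1-\varepsilon(\zeta+\bar\omega)+o(\varepsilon),\qquad \|B(0)\|_4^4=(1+o(1))\varepsilon^2,\qquad \|B(0)\|=o(\sqrt\varepsilon).\tag{4.1}$$

**Theorem 4.1.** *Under (4.1), the zeros of $\det(I-GB(\zeta))$ converge in law to $\mathsf{Gin}$.*

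The first condition in (4.1) gives $\|B(\zeta)-B(0)\|_F=o(\sqrt\varepsilon)$, so the other two hold at every $\zeta$. Also, (4.1) remains true if we add to each $B(\zeta)$ a rank-one matrix of norm $o(\sqrt\varepsilon)$. All the error terms in this section depend only on the rates in (4.1).

### 4.1. Products of determinants

**Lemma 4.2.** *For $i\le k$, let $B_i$ equal $B(\zeta_i)$ up to a rank-one matrix of norm $o(\sqrt\varepsilon)$. Uniformly for bounded $\zeta_i$,*
$$\varepsilon^{k^2}\,\mathbf E\prod_i|\det(I-GB_i)|^2\ \to\ I_k(\zeta):=\int_{\mathbb C^{k\times k}}e^{-\sum_{i,j}|Q_{ij}|^2(\zeta_i+\bar\zeta_j)-\frac12\|Q\|_4^4}\,\frac{dQ}{\pi^{k^2}}.$$

*Proof.* Let $\mathbf B=\bigoplus_iB_i$ and $\mathbf Q=Q\otimes I$. The duality formula [12, 18] reads
$$\mathbf E\prod_i|\det(I-GB_i)|^2=\int e^{-\|Q\|_F^2}\det(I+\mathbf B\mathbf Q\mathbf B^*\mathbf Q^*)\,\frac{dQ}{\pi^{k^2}}.$$
To check it, write the determinants as Grassmann integrals. Averaging over $G$ on the left and over $Q$ on the right produces the same quartic term.

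Replace $Q$ by $Q/\sqrt\varepsilon$, and put $U=\mathbf B\mathbf Q/\sqrt\varepsilon$ and $V=\mathbf B^*\mathbf Q^*/\sqrt\varepsilon$. For fixed $Q$, we have $\|UV\|=o(1)$, $\|UV\|_F=O(1)$, and
$$\operatorname{tr}UV=\frac{\|Q\|_F^2}{\varepsilon}-\sum_{i,j}|Q_{ij}|^2(\zeta_i+\bar\zeta_j)+o(1),\qquad \operatorname{tr}(UV)^2=\|Q\|_4^4+o(1).$$
So the integrand converges pointwise.

For domination, use $|\det(I+UV)|^2\le\det(I+UU^*)\det(I+V^*V)$ together with
$$\ln\det(I+UU^*)\le\|U\|_F^2-\frac{\|U\|_4^4}{2(1+\|U\|^2)}.\tag{4.2}$$
With $x=\|Q\|_F^2$, the integrand is at most $\exp\big(Cx-cx^2/(1+o(1)x)\big)\le Ce^{-x}$. ∎

### 4.2. Removing one eigenvalue

Fix $\zeta_0$ and a vector $u$ such that $v=B(\zeta_0)u$ has norm one. Let $v'=Z_1v/|Z_1v|$. Let $Z'$ and $G'$ be the compressions of $Z$ and $G$ to maps $v^\perp\to v'^\perp$. The pencil $Z'$ again has an invertible slope. Define
$$J(\zeta)=B(\zeta)Z_1B(\zeta_0)=\frac{B(\zeta_0)-B(\zeta)}{\zeta-\zeta_0},\qquad \beta(\zeta)=\frac{v^*J(\zeta)u}{\varepsilon},\qquad S(\zeta)=\frac{J(\zeta)u\,v^*B(\zeta)}{\varepsilon}.$$
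Cramer's rule and the Schur complement formula give
$$|Z_1v|\,|\det Z'|=\varepsilon|\beta|\,|\det Z|,\qquad B':=(Z')^{-1}=B-\frac{Bv'v^*B}{v^*Bv'}=B-\frac S\beta,\tag{4.3}$$
where $B'$ is extended by zero on $v'$.

Now let $u$ be a standard complex Gaussian vector, and let $p$ be the density of $|B(\zeta_0)u|^2$. Let $\nu$ be the law of $u$ given $|B(\zeta_0)u|=1$, multiplied by $\varepsilon p(1)$. Finally, set
$$\Gamma=\sup_\zeta\big(|\beta(\zeta)-1|+\|S(\zeta)\|/\sqrt\varepsilon\big).$$
Here $\zeta$ and $\zeta_0$ lie in a disc strictly smaller than one on which (4.1) holds.

**Lemma 4.3.** *The mass of $\nu$ is $(2\pi)^{-1/2}e^{-2(\operatorname{Re}\zeta_0)^2}+o(1)$, and $\int\Gamma^l\,d\nu=o(1)$ for every $l\ge1$.*

*Proof.* In a singular basis, $|B(\zeta_0)u|^2=\sum_xq_x|u_x|^2$, where $\sum q_x^2\sim\varepsilon^2$ and $\max q_x=o(\varepsilon)$. After centering and dividing by $\varepsilon$, its characteristic function at $y$ tends to $e^{-y^2/2}$ and is bounded by $(1+cy^4)^{-1/2}$. Fourier inversion gives the first claim.

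Split the coordinates into three groups, each with $\sum q_x^2\ge\varepsilon^2/4$. By the same argument, the sum over one group has density at most $C/\varepsilon$. So the marginal of $\nu$ on any two groups has a bounded density with respect to the Gaussian measure. A quadratic form is a sum of nine blocks, each involving at most two groups. Hence, for every matrix $H$,
$$\int|u^*Hu-\operatorname{tr}H|^l\,d\nu\le C_l\|H\|_F^l.$$

By (4.1) and Cauchy's formula, $\|J\|_F=o(\sqrt\varepsilon)$ and $\operatorname{tr}B(\zeta_0)^*J=\varepsilon+o(\varepsilon)$. Moreover $\|B(\zeta_0)^*J\|_F=o(\varepsilon)$ and $\|B(\zeta)^*B(\zeta_0)\|_F=O(\varepsilon)$. Thus, in every $L^l(\nu)$,
$$\beta-1=o(1),\qquad |Ju|=o(\sqrt\varepsilon),\qquad |B^*v|=O(\varepsilon).$$
Since $\beta$ and $S$ are holomorphic, their suprema are bounded by their averages over a larger disc. ∎

### 4.3. Proof of Theorem 4.1

Let $m$ be the size of $Z$. We solve $(Z(\zeta_0)-G)v=0$ for $(\zeta_0,[v])\in\mathbb C\times\mathbb{CP}^{m-1}$, and apply the Kac–Rice formula with the following data:

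- the density of $(Z(\zeta_0)-G)v$ at zero is $\pi^{-m}e^{-|Z(\zeta_0)v|^2}$;
- the Jacobian is $|Z_1v|^2|\det(Z'(\zeta_0)-G')|^2$, and $G'$ is independent of $Gv$;
- $\mathbb{CP}^{m-1}$ has volume $\pi^{m-1}/(m-1)!$.

Writing the density of $B(\zeta_0)u$ in polar coordinates, we get, for nonnegative $F$,
$$\mathbf E\sum_{\zeta_0}F(\zeta_0,v,G')=\int\frac{d^2\zeta_0}{\pi\varepsilon}\int\nu(du)\ \mathbf E\Big[\frac{|Z_1v|^2|\det(Z'(\zeta_0)-G')|^2}{|\det Z(\zeta_0)|^2}\,F(\zeta_0,v,G')\Big].$$
At a solution, $|\det(Z(\zeta)-G)|=|\zeta-\zeta_0|\,|Z_1v|\,|\det(Z'(\zeta)-G')|$, so the formula can be iterated. By (4.3), the intensity of ordered $k$-tuples of distinct zeros is
$$\pi^{-k}\prod_{i<j}|\zeta_i-\zeta_j|^2\int\nu_1(du_1)\cdots\nu_k(du_k)\prod_{i\le j}|\beta_j(\zeta_i)|^2\ \varepsilon^{k^2}\mathbf E\prod_i|\det(I-GB^{(k)}(\zeta_i))|^2.\tag{4.4}$$
Here $\nu_j$, $\beta_j$, $S_j$, $\Gamma_j$ and $B^{(j)}=B^{(j-1)}-S_j/\beta_j$ refer to the $j$-th step.

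Fix a disc of radius $K$ centered at zero, and define $\Gamma_j$ on the disc of radius $K+2^{-j}$. Call step $j$ *good* if $\Gamma_j\le\eta_j$. After good steps, (4.1) still holds. So, by Lemma 4.3, we can choose the sequences $\eta_j\to0$ successively, slowly enough that all moments of $\Gamma_j/\eta_j$ tend to zero when the earlier steps are good.

By Lemmas 4.2 and 4.3, the part of (4.4) in which all steps are good converges uniformly to
$$\varrho_k(\zeta)=\pi^{-k}(2\pi)^{-k/2}\prod_{i<j}|\zeta_i-\zeta_j|^2\prod_ie^{-2(\operatorname{Re}\zeta_i)^2}\,I_k(\zeta).$$

Consider next the part in which only the last step is bad. Put $a=1+\Gamma_k/\eta_k$ and drop the step index. Since $S$ has rank one,
$$\beta\det(I-GB')=(\beta-a)\det(I-GB)+a\det\big(I-G(B-S/a)\big).$$
Lemma 4.2 applies to $B$ and to $B-S/a$. This part is therefore bounded by $C\sup\int_{\Gamma_k>\eta_k}a^{2k}\,d\nu_k=o(1)$, the supremum being over good earlier steps.

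Let $\mathsf n$ be the number of zeros in the disc, and let $\mathsf n_k$ be the number of $k$-tuples in it whose steps are all good. By considering the first bad step, we see that with probability tending to one all $k$-tuples are of this kind. We have also shown that $\mathbf E[\mathsf n_k(\mathsf n-k)]\le C$, since this counts the $(k+1)$-tuples whose first $k$ steps are good. As $\mathsf n_k\le\mathsf n^k$, the variables $\mathsf n_k$ are uniformly integrable.

So the zero processes are tight, and every limit has correlation functions $\varrho_k$. The pencil $(\sqrt m+\zeta)I_m$ satisfies (4.1) with $\varepsilon=m^{-1/2}$. Hence the $\varrho_k$ are the correlation functions of $\mathsf{Gin}$. ∎

## 5. Proof of Theorem 2.3

### 5.1. Notation

Let $D=\operatorname{diag}(h)$ and $\mu=\mathbf Ew$. The matrices $(\sqrt d/\vartheta_2)A$ and $(W\odot M)D$ have the same eigenvalues. We may assume that $D$ is invertible, because a small enough change of $\varphi$ moves all eigenvalues by less than $1/n$. Set
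$$z(\zeta)=\sqrt d\,e^{\mathrm i\theta}\Big(1+\frac\zeta{\sqrt N}\Big),\qquad T=(\ln n)^{1/10},\qquad \kappa_*=\frac T{\sqrt n},\qquad \sigma^2=\frac{\kappa_*}n,\qquad \varepsilon=\frac d{\kappa_*\sqrt N}.$$
The product $\varepsilon T$ has a positive limit.

Give each pair $(i,j)$ a Poisson clock of rate $1/n$, whose rings carry independent marks distributed as $w$. Let $(X_s)_{ij}$ be the first mark if the clock has rung by time $s$, and zero otherwise. At time $d_n=-n\ln(1-d/n)$, the matrix $X_s$ has the law of $W\odot M$.

We stop at $s_*=d_n-\kappa_*$ and define
$$Y=X_{s_*}+\mu\sigma^2\mathbf 1\mathbf 1^\top,\qquad B(\zeta)=\sigma\big(z(\zeta)D^{-1}-Y\big)^{-1}.$$
Write the sum of the marks received by $(i,j)$ during $(s_*,d_n]$ as $\mu\sigma^2+\sigma E_{ij}$. The variables $E_{ij}$ are independent, centered, of variance one, and independent of $Y$.

With probability $1-O(\kappa_*)$, every ring in $(s_*,d_n]$ is the first ring of its clock. On this event $X_{d_n}=Y+\sigma E$. Wherever $B$ is holomorphic, the rescaled eigenvalues are then the zeros of
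$$\xi(\zeta)=\det(I-EB(\zeta)).$$

### 5.2. Structure of the resolvent and invariance

Define the real variable $\mathcal N_n$ by $\|B(0)\|_F^2=1+2\varepsilon\mathcal N_n$.

**Theorem 5.1** (the resolvent before the threshold). *The variable $\mathcal N_n$ converges in law to $\mathcal N$. There is $c>0$ such that, for each fixed disc, with probability tending to one, $B$ is holomorphic on the disc and satisfies there*
$$\big|\operatorname{tr}B(\zeta)B(\omega)^*-1+\varepsilon(\zeta+\bar\omega-2\mathcal N_n)\big|\le\varepsilon T^{-c},\tag{5.1}$$
$$\big|\varepsilon^{-2}\|B(0)\|_4^4-1\big|\le T^{-c},\qquad \|B(0)\|^2\le\varepsilon T^{-c},\tag{5.2}$$
$$\sum_{x,y}|B(\zeta)_{xy}|^4\le Cn\sigma^4,\qquad \|B(\zeta)^\top B(\omega)\|_F+|\operatorname{tr}B(\zeta)^\top B(\omega)|\le n^{-c}.\tag{5.3}$$

The last bound is the reason why a real matrix has the statistics of a complex one.

**Proposition 5.2** (invariance). *Let $B$ be a deterministic sequence satisfying (4.1) and (5.3) on each disc. Let $f\in C_c^\infty(\mathbb C)$ be real, and let $\phi:\mathbb R\to\mathbb R$ be bounded with three bounded derivatives. With $\xi^G=\det(I-GB)$,*
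$$\mathbf E\,\phi\Big(\sum_{\xi(\zeta)=0}f(\zeta)\Big)-\mathbf E\,\phi\Big(\sum_{\xi^G(\zeta)=0}f(\zeta)\Big)\to0.$$

### 5.3. Conclusion

By a diagonal argument, there are events of probability tending to one on which (5.1)–(5.3) eventually hold on every fixed disc. Take any sequence of realizations of $Y$ in these events along which $\mathcal N_n\to x$. Then $\zeta\mapsto B(\zeta+x)$ satisfies (4.1) and (5.3).

By Theorem 4.1 and Proposition 5.2, the conditional law of the zeros of $\xi$ converges to that of $\mathsf{Gin}+x$. Since $\mathcal N_n\Rightarrow\mathcal N$, Theorem 2.3 follows. ∎

## 6. Invariance for determinants: proof of Proposition 5.2

### 6.1. Truncation

By the Cauchy–Binet formula, $\xi=\sum_k\xi_k(B)$, where $\xi_k(B)=(-1)^k\operatorname{tr}\wedge^k(EB)$. The minors of $E$ are orthogonal in $L^2$, and those of order $k$ have second moment $k!$. Using (4.1) and (4.2), we get for $k\ge1$
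$$\mathbf E|\xi_k|^2=k!\,\|\wedge^kB\|_F^2\le k!\,k^{-k}\det(I+kBB^*)\le C\sqrt k\,e^{-k\varepsilon}.\tag{6.1}$$
In particular $\mathbf E|\xi|^2\le CT^{3/2}$.

Set $k_0=\lceil T^2\rceil$ and $\Lambda=e^{\sqrt{\ln n}}$. For every constant $C$, we have $k_0^{Ck_0}=\Lambda^{o(1)}$ and $\Lambda^{Ck_0}=n^{o(1)}$.

Let $\tilde B$ be obtained from $B$ by setting to zero the entries of modulus larger than $\sigma\Lambda n^{-1/4}$. By (5.3), $\|B-\tilde B\|_F^2\le CT/\Lambda^2$. Put $\tilde\xi=\sum_{k\le k_0}\xi_k(\tilde B)$. Since $\|\wedge^kB-\wedge^k\tilde B\|_F\le k2^k\|B-\tilde B\|_F$, (6.1) gives
$$\mathbf E|\xi-\tilde\xi|^2\le Ce^{-cT}.\tag{6.2}$$
These bounds also hold with $G$ in place of $E$.

### 6.2. Interpolation

For $u\in[0,1]$, replace $E$ by $E^{(u)}+\sqrt{1-u}\,G$, where $E^{(u)}$ is centered compound Poisson with jumps $w/\sigma$ and intensity $u\sigma^2$. The entries of this matrix are independent and centered, and their cumulants of order $b\ge2$ are at most $C^b\sigma^{2-b}$. Let $\partial_{ij}$ be the derivative in entry $(i,j)$. We claim that, uniformly,
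$$\mathbf E|\partial_{ij}\tilde\xi(\zeta)|^4\le\sigma^4n^{-1+o(1)},\qquad \mathbf E\Big|\sum_{i,j}\partial_{ij}\tilde\xi(\zeta)\,\partial_{ij}\tilde\xi(\omega)\Big|^2\le e^{-T}.\tag{6.3}$$

To see this, write
$$\xi_k(\tilde B)=\frac{(-1)^k}{k!}\sum_{\pi\in\mathfrak S_k}\operatorname{sgn}(\pi)\sum_{i_1,j_1,\dots,i_k,j_k}\ \prod_{l=1}^kE_{i_lj_l}\tilde B_{j_li_{\pi(l)}},$$
and expand the expectations in cumulants. There are at most $k_0^{Ck_0}$ terms, each associated with a partition of the factors $E$ into blocks of size at least two. A block of size $b$, together with its two summation indices and its $b$ factors $\tilde B$, contributes at most
$$n^2\,C^b\sigma^{2-b}(\sigma\Lambda n^{-1/4})^b=T(C\Lambda)^b\,n^{(2-b)/4}.$$
In the first expectation of (6.3), four factors $\tilde B$ remain. This proves the first bound.

In the second expectation, each sum over $(i,j)$ acts as a block of size two. So the partitions with a larger block contribute at most $n^{-1/4+o(1)}$. A pairing gives a product of traces of words of length at least two in $\tilde B(\zeta)$, $\tilde B(\omega)$, their transposes and their conjugates. Each such trace is bounded by the product of the Frobenius norms of its letters.

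Because of the summation over $j$, one of these words contains $H=\tilde B(\zeta)^\top\tilde B(\omega)$. Its trace is at most $C^{k_0}(\|H\|_F+|\operatorname{tr}H|)\le C^{k_0}\sqrt T/\Lambda$. This proves the second bound.

Now let $\delta=e^{-\sqrt T}$ and $\ell(x)=\frac12\ln(|x|^2+\delta^2)$. For a fixed finite signed measure $\mathfrak m$ of compact support, put $F(\xi)=\phi\big(\int\ell(\xi)\,d\mathfrak m\big)$. The first three derivatives of $\ell$ are $O(\delta^{-3})$, and $\tilde\xi$ is affine in each entry.

Differentiate $\mathbf EF(\tilde\xi)$ in $u$, and expand the Poisson generator to second order. The Hermitian part of the Hessian cancels with the Gaussian generator. What remains is at most
$$C\delta^{-3}\sup_{\zeta,\omega}\Big(\mathbf E\Big|\sum_{i,j}\partial_{ij}\tilde\xi(\zeta)\partial_{ij}\tilde\xi(\omega)\Big|+\frac1\sigma\sum_{i,j}\mathbf E|\partial_{ij}\tilde\xi(\zeta)|^3\Big)\le C\delta^{-3}\big(e^{-T/2}+n^{-1/4+o(1)}\big).$$
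With (6.2), we obtain
$$\mathbf EF(\xi)-\mathbf EF(\xi^G)\to0,\tag{6.4}$$
uniformly over the translates of $\phi$.

### 6.3. From determinants to zeros

The law of $G$ is invariant under multiplication by a phase, so Jensen's formula gives $\mathbf E\ln|\xi^G(0)|\ge0$. Together with (6.1), this implies $\mathbf E\big|\ln|\xi^G(0)|\big|\le C\ln T$.

Apply (6.4) with $\mathfrak m$ the Dirac mass at $0$. We find that $|\xi(0)|$ and $|\xi^G(0)|$ both exceed $\exp(-T^{1/10})$ with probability tending to one. By (6.1) and subharmonicity, both functions are also bounded by $T$ on any fixed disc, with probability tending to one. The Poisson–Jensen formula then bounds the $L^2$ norm of $\ln|\xi|$ on the support of $f$ by $CT^{1/10}$.

We have $0\le\ell(x)-\ln|x|\le\delta+2T^{-1/2}\ln^2|x|$. It follows that $\ell(\xi)-\ln|\xi|\to0$ in $L^1$ of the support of $f$, in probability, and likewise for $\xi^G$. Finally,
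$$\sum_{\xi(\zeta)=0}f(\zeta)=\frac1{2\pi}\int\nabla^2f\,\ln|\xi|\,d^2\zeta,$$
so (6.4) with $d\mathfrak m=\frac1{2\pi}\nabla^2f\,d^2\zeta$ concludes the proof. ∎

## 7. The resolvent along the graph process: proof of Theorem 5.1

### 7.1. Setting and stopping time

Let $z_0=z(0)$. Fix two further points $z(\zeta)$ and $z(\omega)$, with $\zeta,\omega$ in a given disc. Below, $z$ and $z'$ range over these three points, and all estimates are uniform in $\zeta,\omega$. For $s\le s_*$, put
$$\kappa=d_n-s,\qquad t=\kappa\sqrt n\in[T,C\sqrt n],\qquad R=(zD^{-1}-X_s)^{-1}.$$
A prime refers to the point $z'$. At time zero, $R=D/z$.

By the assumption on $\vartheta_1/\vartheta_2$, we can choose constants $\alpha,\alpha_1,\delta_0>0$ such that
$$\limsup_n\frac{|h|_\infty}{\sqrt d}<\alpha<\alpha_1<\frac1{w_\infty},\qquad \frac{w_\infty\alpha_1^2}{1-w_\infty\delta_0}\le\alpha-\delta_0 .\tag{7.1}$$
Call $(i,j)$ *dangerous* if $|R_{ji}|>\alpha_1$ for one of the three resolvents. We modify the process by ignoring the rings at dangerous pairs. Section 7.2 shows that such rings are unlikely to occur.

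A ring at $(i,j)$ with mark $w$ then adds to $R$ the matrix
$$\Delta=\tilde w\,Re_ie_j^\top R.$$
Here $\tilde w=w/(1-wR_{ji})$, except that $\tilde w=0$ if the pair is dangerous or has rung before. Let $r_{ij}$ be the sum of the three values $|R_{ji}|$, plus one if the pair has rung before. In all cases,
$$|\tilde w|\le C,\qquad \tilde w=w+O(r_{ij}),\qquad \tilde w=w+w^2R_{ji}+O(r_{ij}^2).\tag{7.2}$$
We write $\langle\cdot\rangle=\frac1n\sum_{i,j}\mathbf E_w[\cdot]$. The drift of a function $F(R)$ is $\mathcal LF=\langle F(R+\Delta)-F(R)\rangle$.

Let $a_x=|Re_x|^2$ and $b_x=|R^*e_x|^2$. The main quantities are $\Phi=\operatorname{tr}RR'^*$ and
$$F_1=\sum_{x,y}|R_{xy}|^4,\qquad F_2=\sum_xa_x^2,\qquad F_3=\sum_xb_x^2,\qquad F_4=\|R\|_4^4 .$$
We will compare $\mathbf f=\frac1n(F_1,\kappa^2F_2,\kappa^2F_3,\kappa^4F_4)$ with
$$\bar{\mathbf f}(s)=\frac{m_4}{d^2-\gamma ds}\,(1,d^2,d^2,d^4).$$
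We also need the following auxiliary quantities, where $p=600$:
$$\Sigma=\sum_{x,y}(|R_{xy}|-\alpha)_+^p,\qquad g=\frac{\mathbf 1^\top R\mathbf 1}n,\qquad H=R'^\top R,\qquad U=\|H\|_F^2+\Big|\operatorname{tr}H-\frac n{zz'-s}\Big|^2.$$
Since $z_0$ is not real, $1/(zz'-s)$ and $\bar g:=m_1/(z-\mu m_1s)$ are bounded.

Let $\tau$ be the first time at which one of the following conditions fails, or $s_*$ if none fails earlier.

- **(a)** At most $2dn$ pairs have rung, and at most $\ln n$ in each row and column.
- **(b)** $\Sigma\le n$.
- **(c)** $a_x,b_x\le n^{0.01}/\kappa$ for all $x$.
- **(d)** $|R\mathbf 1|^2,|R^\top\mathbf 1|^2\le n\ln^2n/\kappa$, and $|g-\bar g|\le n^{-1/8}$.
- **(e)** $\bar{\mathbf f}/2\le\mathbf f\le2\bar{\mathbf f}$ in each coordinate.
- **(f)** $|n/\Phi-\kappa|\le\sqrt{T/n}$.
- **(g)** $U\le n^{1.1}\kappa^{-3}$.

They all hold at time zero. Say that an event is *very likely* if it has probability $1-O(\ln^{-2}n)$. We will show that each condition very likely still holds at time $\tau$, so that $\tau=s_*$. For (a), this is a Chernoff bound. From now on, all processes are stopped at $\tau$.

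Before $\tau$, we have $\sum_{x,y}|R_{xy}|^l\le Cn$ for $4\le l\le p$, and
$$\Phi=(1+O(t^{-1/2}))\frac n\kappa,\qquad \|R\|\le\|R\|_4\le\frac{Cn^{1/4}}\kappa,\qquad \|r\|_F^2\le\frac{Cn}\kappa .$$
In particular,
$$\frac{\|R\|^2}n\le\frac C{t\kappa},\qquad \frac{\|R\|\,\|r\|_F}n\le\frac C{\sqrt t\,\kappa}.\tag{7.3}$$
By (7.2) and (d),
$$\langle\Delta\rangle=\Delta_0+\frac1nRKR,\qquad \Delta_0=\frac\mu nR\mathbf 1\mathbf 1^\top R,\qquad \|\Delta_0\|_F\le\frac{\ln^2n}\kappa,\qquad |K_{ij}|\le Cr_{ij}.\tag{7.4}$$

By (a) and (c), every row and every column of $r$ has average at most $n^{-1/5}$. So, for nonnegative vectors $u,v$ and $l\in\{2,4\}$,
$$\langle|\tilde w|^lu_iv_j\rangle=\frac{\mathbf Ew^l}n|u|_1|v|_1+O\big(n^{-1/5}\min(|u|_\infty|v|_1,|u|_1|v|_\infty)\big).\tag{7.5}$$
In particular, $\langle|\tilde w|^2a_iv_j\rangle$ and $\langle|\tilde w|^2v_ib_j\rangle$ both equal $(1+O(t^{-c}))|v|_1/\kappa$.

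Call a process started at zero *negligible* if, for some $c>0$:

- its drift and the rate of its predictable variation are $O(t^{-c}/\kappa)$;
- its jumps larger than $n^{-c}$ occur at rate $O(n^{-c}/\kappa)$.

**Lemma 7.1.** *A negligible process is very likely bounded by $T^{-c'}$ at all times, for some $c'>0$.*

*Proof.* Very likely no large jump occurs. By Cauchy–Schwarz, deleting the large jumps changes the drift by $O(n^{-c/2}/\kappa)$. We have $\int t^{-c}\kappa^{-1}ds\le CT^{-c}$. By Freedman's inequality, the remaining martingale exceeds $T^{-c/4}$ with probability at most $C\exp(-T^{c/2}/C)$. This is $O(\ln^{-2}n)$. ∎

### 7.2. Large entries: condition (b)

For $\chi(u)=(|u|-\alpha)_+^p$, Taylor's formula gives
$$\chi(u+v)\le\chi(u)+\nabla\chi(u)\cdot v+C|u|^{p-2}|v|^2+C|v|^p\,1_{|v|>\alpha-\delta_0},$$
because the remainder vanishes when $|u|\le\delta_0$ and $|v|\le\alpha-\delta_0$.

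Take $u=R_{xy}$ and $v=\tilde wR_{xi}R_{jy}$. By (7.1), the indicator vanishes unless $|R_{xi}|>\alpha_1$, $|R_{jy}|>\alpha_1$ or $|R_{ji}|>\delta_0$. So the last term is at most a constant times
$$\chi(R_{xi})|R_{jy}|^p+|R_{xi}|^p\chi(R_{jy})+|R_{xi}|^2|R_{jy}|^2|R_{ji}|^4 .$$

Next, $\langle|\Delta_{xy}|^2\rangle\le Cb_xa_y/n$ and $|(RKR)_{xy}|\le\sqrt{b_xa_y}\,\|K\|_F$. By (7.4), the entrywise $\ell^p$ norm of $\langle\Delta\rangle$ is thus at most $C\ln^2n/\kappa$. Summing over $x,y$ and using Hölder's inequality, we get
$$\mathcal L\Sigma\le C\Sigma+Cn^{1-1/p}\kappa^{-1}\ln^2n+Cn^{0.02}\kappa^{-2}.$$

Initially $\Sigma=0$, so Gronwall's lemma gives $\mathbf E\Sigma\le n^{1-c}$ at all times. Hence (b) very likely holds at $\tau$. Dangerous rings occur at rate at most $C\Sigma/n$, summed over the three points. So very likely none occurs up to $\tau$.

### 7.3. Rows, columns and the mean: conditions (c) and (d)

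Let $k=p/2$ and $\Pi=\sum_xa_x^k\ge cn$. By Taylor's formula and Young's inequality, all vectors $u,v$ satisfy
$$|u+v|^{2k}\le|u|^{2k}+2k|u|^{2k-2}\operatorname{Re}u^*v+(k+\tfrac12)|u|^{2k-2}|v|^2+C|u|^{2k-4}|u^*v|^2+C|v|^{2k}.$$
Take $u=Re_x$ and $v=\Delta e_x$, and sum over $x$. By (7.3)–(7.5), the last four terms contribute to $\mathcal L\Pi$ at most, respectively,
$$C\Pi^{1-1/p}\frac{\ln^2n}\kappa+\frac{C\Pi}{\sqrt t\,\kappa},\qquad \big(k+\tfrac12+o(1)\big)\frac\Pi\kappa,\qquad \frac{C\Pi}{t\kappa},\qquad C\Pi .$$
So $e^{-Cs}\kappa^{k+1}\Pi$ is a supermartingale, started at $O(n)$. Very likely $\kappa^{k+1}\Pi\le n^{3/2}$ at all times, and then $(\kappa a_x)^{300}\le n^2$. The same argument applies to $b_x$. This gives (c).

Since $\Delta_0\mathbf 1=\mu gR\mathbf 1$, we have
$$\mathcal L|R\mathbf 1|^2\le\Big(\frac{1+Ct^{-c}}\kappa+C\Big)|R\mathbf 1|^2 .$$
Thus $\kappa|R\mathbf 1|^2/n$ is a supermartingale up to a bounded deterministic factor, and it very likely stays below $\ln^2n$. The same holds for $R^\top\mathbf 1$.

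Finally, $\mathcal Lg=\mu g^2+O(n^{-1/2}\kappa^{-3/2}\ln^2n)$, and the variation of $g$ has rate $O(n^{-1}\kappa^{-2}\ln^4n)$. The function $\bar g$ solves $\partial_s\bar g=\mu\bar g^2$ with the same initial value. Doob's inequality and Gronwall's lemma give (d).

### 7.4. The quartic system: condition (e)

Let $F$ be one of the $F_l$. Write $F(R+\Delta)-F(R)=P_1+P_2+P_3+P_4$, where $P_k$ has degree $k$ in $\Delta$. We omit $F_3$, which is symmetric to $F_2$.

*The linear term.* We have $P_1=4\operatorname{Re}\,\tilde w\,(RV^*R)_{ji}$, where $V$ equals $(|R_{xy}|^2R_{xy})_{xy}$, $R\operatorname{diag}(a)$ and $RR^*R$ for $l=1,2,4$. In these three cases, $\|RV^*R\|_F$ is bounded by
$$F_1^{3/4}(F_2F_3)^{1/4},\qquad \|R\|F_2,\qquad \|R\|F_4,$$
and hence always by $CFn^{1/4}/\kappa$. Also $|\operatorname{tr}V^*\Delta_0|\le F^{3/4}\|\Delta_0\|_F$, and $F\ge cn$. By (7.4),
$$|\langle P_1\rangle|\le Ct^{-c}F/\kappa,\qquad \langle P_1^2\rangle\le CF^2/(t\kappa).$$

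*The other terms.* Let $c_i=\sum_x|R_{xi}|^4$ and $\hat c_j=\sum_y|R_{jy}|^4$. By (b) and (c), both are at most $n^{0.02}/\kappa$. A direct expansion gives $P_2=2|\tilde w|^2Q+O(\hat Q)$ and $|P_3|\le C(\hat QP_4)^{1/2}$, where
$$\begin{array}{c|c|c|c}
l& Q&\hat Q&P_4/|\tilde w|^4\\ \hline
1&0&\sum_{x,y}|R_{xy}R_{xi}R_{jy}|^2&c_i\hat c_j\\
2&a_i\sum_ya_y|R_{jy}|^2&\sum_y|(R^*R)_{yi}R_{jy}|^2&a_i^2\hat c_j\\
4&a_i((RR^*)^2)_{jj}+((R^*R)^2)_{ii}\,b_j&|(RR^*R)_{ji}|^2&a_i^2b_j^2
\end{array}$$
In the three rows, $n\langle\hat Q\rangle$ is at most $(F_1F_2F_3)^{1/2}$, $\|R\|^2F_2$ and $\|R\|^2F_4$. So $\langle\hat Q\rangle\le CF/(t\kappa)$.

We evaluate the terms $Q$ and $P_4$ by (7.5). Writing $\mu_4=\mathbf Ew^4$, we obtain, up to errors $O(t^{-c}F_l/\kappa)$,
$$\mathcal LF_1=\frac{\mu_4F_1^2}n,\qquad \mathcal LF_2=\frac{2F_2}\kappa+\frac{\mu_4F_1F_2}n,\qquad \mathcal LF_4=\frac{4F_4}\kappa+\frac{\mu_4F_2F_3}n .$$

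*Fluctuations.* Put $\eta^4=P_4/F$. The table shows that $\langle\eta^4\rangle\le C$ and $\eta^4\le Cn^{-0.46}/\kappa$, so $\langle\eta^8\rangle\le Cn^{-0.46}/\kappa$. Since $F^{1/4}$ is a norm, the relative jump of $F$ is $O(\eta+\eta^4)$. Jumps with $\eta>n^{-0.01}$ have rate $O(n^{-c}/\kappa)$.

The remainder $P_*=P_2+P_3+P_4$ is nonnegative by convexity. It satisfies $P_*\le CF(\eta^2+\eta^4)$ and $\langle P_*\rangle\le CF/\kappa$. Splitting according to whether $\eta\le n^{-0.01}$ gives $\langle P_*^2\rangle\le Cn^{-0.02}F^2/\kappa$.

We have shown that
$$\mathbf f(s)-\mathbf f(0)-\mu_4\int_0^s(f_1^2,\ f_1f_2,\ f_1f_3,\ f_2f_3)$$
is negligible. The function $\bar{\mathbf f}$ solves the corresponding differential equation, and $\mathbf f(0)=\bar{\mathbf f}(0)+O(n^{-1/2})$. By Lemma 7.1 and Gronwall's lemma, very likely
$$\sup_{s\le\tau}|\mathbf f-\bar{\mathbf f}|\le T^{-c}.\tag{7.6}$$

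### 7.5. The position of the edge: condition (f)

A jump of $\Phi$ equals $J_1+J_2$, where
$$J_1=\operatorname{tr}(\Delta R'^*+R\Delta'^*),\qquad J_2=\tilde w\,\overline{\tilde w'}\,(R'^*R)_{ii}(RR'^*)_{jj}.$$
We have $\|RR'^*R\|_F\le Cn^{3/4}\kappa^{-3}$. The diagonals of $R'^*R$ and $RR'^*$ have Euclidean norm at most $C\sqrt n/\kappa$, and their entries are at most $n^{0.01}/\kappa$. Using (7.4) for $J_1$ and the last expansion in (7.2) for $J_2$, we find
$$|\langle J_1\rangle|\le Cn^{1/4}\big(\kappa^{-2}\ln^2n+\kappa^{-7/2}\big),$$
$$\Big|\langle J_2\rangle-\frac{\Phi^2}n\Big|\le\frac C{\kappa^2}\Big(\|R\|+\|R'\|+\frac{n^{0.02}\|r\|_F^2}n\Big)\le\frac{Cn^{1/4}}{\kappa^3},$$
$$\langle|J_1|^2\rangle\le C\sqrt n\,\kappa^{-6},\qquad \langle|J_2|^2\rangle\le Cn\kappa^{-4},\qquad |J_1|+|J_2|\le Cn^{0.26}\kappa^{-2}.$$

The corresponding jump of $n^{3/2}/\Phi$ is
$$-n^{3/2}\Phi^{-2}(J_1+J_2)+O\big(n^{-3/2}\kappa^3|J_1+J_2|^2\big).$$
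Hence, up to a negligible process, $-\sqrt n\,(n/\Phi-z\bar z'+s)$ is the compensated sum of the jumps $n^{3/2}\Phi^{-2}J_2$.

Let $\mathcal M$ be the compensated sum of the jumps $n^{-1/2}\kappa^2w^2a_ib_j$, evaluated at $z_0$. We claim that the difference between these two martingales is negligible. Both have jumps $O(n^{-0.4})$ and variation rate $O(1)$, which is enough when $\kappa\le n^{-1/8}$.

Suppose now that $\kappa\ge n^{-1/8}$. From $zD^{-1}R=I+X_sR$ and (a), we get $\|D^{-1}R\|\le Cn^{3/8}\ln n$, and similarly for $RD^{-1}$. By the resolvent identity, $R(z)$ is obtained from $R(z_0)$ by multiplying on the left, or on the right, by $I+O(n^{-1/9})$. Moreover $n/\Phi=\kappa(1+O(n^{-c}))$, and $\tilde w$ can be replaced by $w$ using (7.2). So the variation rate of the difference is $O(n^{-c})$, which proves the claim.

Thus, very likely, for all $s\le\tau$,
$$\frac n\Phi=z\bar z'-s-\frac{\mathcal M_s+O(T^{-c})}{\sqrt n}.\tag{7.7}$$
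The variation rate of $\mathcal M$ is $\mu_4f_2f_3\le C$. By Freedman's inequality, very likely $\sup|\mathcal M|\le T^{1/4}$. This gives (f).

### 7.6. Transposes: condition (g)

A jump of $H$ is the sum of the rank-one matrices
$$H_1=\tilde w\,He_ie_j^\top R,\qquad H_2=\tilde w'\,R'^\top e_je_i^\top H,\qquad H_3=\tilde w\tilde w'H_{ii}\,R'^\top e_je_j^\top R .$$
Put $q=n^{0.52}\kappa^{-3/2}$. By (7.2)–(7.4), in trace norm,
$$\langle H_1+H_2\rangle=O\Big(\frac{\sqrt{U/t}+q}\kappa\Big),\qquad \langle H_3\rangle=\frac{\operatorname{tr}H}n\,H+O\Big(\frac q\kappa\Big).$$
By (7.3), (7.5) and (c), for $l=1,2$,
$$\langle\|H_l\|_F^2\rangle\le(1+o(1))\frac U\kappa,\qquad \langle|\operatorname{tr}H_1^*H_2|+|\operatorname{tr}H_l|^2\rangle\le\frac{CU}{t\kappa},\qquad \langle\|H_3\|_F^2\rangle\le\frac{Cq^2}\kappa .$$

Condition (g) gives $|\operatorname{tr}H|/n\le C+o(1)/\kappa$. Also, $y=n/(zz'-s)$ solves $\partial_sy=y^2/n$. By Young's inequality, the drift of $U$ is therefore at most
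$$\Big(\frac3\kappa+C\Big)U+Cn^{1.04}\kappa^{-4}.$$
Initially $U\le Cn$, so $\mathbf E[\kappa^3U]\le Cn^{1.04}\ln n$ at time $\tau$. This gives (g).

We conclude that, very likely, $\tau=s_*$, all the conditions hold at that time, and the modified process coincides with the original one.

### 7.7. The operator norm

Let $\Theta=\operatorname{tr}(RR^*)^3\ge cn$, at $z=z_0$. Let $u$ and $v$ be the unit vectors along $Re_i$ and $R^*e_j$, and put $\lambda^4=|RR^*u|^2+|R^*Rv|^2$. By (7.5), $\langle\|\Delta\|^2\lambda^4\rangle=(2+o(1))\Theta/\kappa$.

We expand a jump of $\Theta$ and bound each contribution to the drift.

- The linear terms contribute at most $C\Theta/(\sqrt t\,\kappa)+C\Theta^{5/6}\ln^2n/\kappa$, by (7.4).
- The six terms with $\Delta$ and $\Delta^*$ adjacent add up to $3\|\Delta\|^2\lambda^4$.
- The three other terms with one $\Delta$ and one $\Delta^*$ contribute at most $CF_4^2/n$.
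- The terms with two $\Delta$ or two $\Delta^*$ contribute at most $C\|R\|^2\Theta/n$.
- A term of degree $l\ge3$ is at most $\|\Delta\|^l\lambda^{6-l}$. By Young's inequality, these terms add up to at most $\frac1{10}\|\Delta\|^2\lambda^4+C\|\Delta\|^6$.

Hence $\mathcal L\Theta\le6.5\,\Theta/\kappa+Cn\kappa^{-8}+Cn^{1.06}\kappa^{-6}$. Integrating, $\mathbf E[\kappa^{6.5}\Theta]\le Cn\kappa_*^{-1/2}$ at time $\tau$. So at time $s_*$, the variable $\sigma^6\Theta$ is $O(T^{-4})$ in probability. With probability tending to one,
$$\sigma^2\|R(z_0)\|^2\le T^{-5/4}.\tag{7.8}$$

### 7.8. The determinant

The process $\ln\det(I-X_sD/z)$ jumps by $\ln(1-wR_{ji})$ when a ring is accepted. Its drift and its variation rate are $O(1/\kappa)$. So it is $O(\ln n)$ at time $s_*$, with probability tending to one.

The difference between its values at $z$ and at $z_0$ is negligible. Indeed, let $\check R=R(z)-R(z_0)$. By (f), $\|\check R\|_F^2\le Ct^{-1/2}n/\kappa$. A jump of the difference equals $-w\check R_{ji}+O(|\check R_{ji}|r_{ij})$, and it is $O(|\check R_{ji}|)$.

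By (d), the drift of the difference is $O(n^{-1/8}+t^{-1/4}/\kappa)$. Its variation rate is $O(t^{-1/2}/\kappa)$. Since $F_1\le Cn$, its jumps larger than $n^{-c}$ have rate at most
$$C\min\big(n^{2c}t^{-1/2}/\kappa,\ n^{4c}\big)\le Cn^{4c-1/8}/\kappa .$$
By Lemma 7.1, the ratio of the two determinants is very likely $1+o(1)$.

### 7.9. End of the proof

*Estimates at fixed points.* At time $s_*$, the Sherman–Morrison formula and (d) give $\|B-\sigma R\|_F\le C\sigma\ln^2n$. They also give
$$\mathcal D(\zeta):=\det(I-YD/z)=(1+o(1))\det(I-X_{s_*}D/z).$$
Now (5.2) follows from (7.6), (7.8) and the identity $\bar f_4(d)=(\varepsilon T)^2$. For each fixed pair $(\zeta,\omega)$, (5.3) very likely holds, by (e) and (g). By (7.7), very likely
$$\operatorname{tr}B(\zeta)B(\omega)^*=1-\varepsilon(\zeta+\bar\omega)+\mathcal M_{s_*}/T+O(T^{-1-c}),$$
and the same formula holds at $(0,0)$. This gives (5.1) at $(\zeta,\omega)$, and shows that $\mathcal N_n=\mathcal M_{s_*}/(2\varepsilon T)+o(1)$.

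The jumps of $\mathcal M$ tend to zero. By (7.6), its predictable variation at time $s_*$ is, in probability,
$$\bar f_4(d)-\bar f_4(0)+o(1)=\gamma(\varepsilon T)^2+o(1).$$
The martingale central limit theorem gives $\mathcal N_n\Rightarrow\mathcal N$.

*A polynomial bound.* The centered matrix $\underline Y=Y-\mathbf EY$ has independent entries of variance at most $s_*/n\le|z|^2/n$. In a minor of $I-\underline YD/z$, distinct permutations give orthogonal terms. Group them according to the set $\mathcal I$ of columns in which an entry of $\underline Y$ is used. The second moment of the minor is then at most
$$\sum_{\mathcal I\subset[n]}|\mathcal I|!\prod_{x\in\mathcal I}\frac{h_x^2}n\le n+1 .$$

Since $\mathbf EY$ has rank at most one, each minor of $I-YD/z$ is a combination of at most $n^2+1$ such minors, with bounded coefficients. By subharmonicity, $\mathcal D$ and the adjugate of $I-YD/z$ are bounded by $n^C$ on any fixed disc, with probability tending to one. By Section 7.8, $|\mathcal D(0)|\ge n^{-C}$ with probability tending to one.

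*From points to discs.* Let $\Psi$ be a random holomorphic function on a disc or a bidisc, with values in a normed space. Assume that $\sup\|\Psi\|\le n^C$ with probability tending to one, and that $\|\Psi\|\le1$ very likely at each point, uniformly.

By Fubini's theorem, the set $\{\|\Psi\|>1\}$ has expected measure $O(\ln^{-2}n)$. So $\int\ln_+\|\Psi\|\to0$ in probability. The function $\ln_+\|\Psi\|$ is plurisubharmonic. Hence $\|\Psi\|\le2$ on the concentric domain of half the radius, with probability tending to one.

Apply this first to $\Psi=4(\mathcal D/\mathcal D(0)-1)$. We get $|\mathcal D|\ge n^{-C}/2$ on any fixed disc, so $B$ is holomorphic and polynomially bounded there. Then apply it to the expressions in (5.1), as a function of $(\zeta,\bar\omega)$, and in (5.3), each divided by its pointwise bound. After adjusting $c$ and $C$, this proves Theorem 5.1. ∎

## 8. Some possible improvements

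The following extensions are not proved here.

**The real axis.** At $\theta\in\{0,\pi\}$, condition (g) fails, and real Ginibre statistics are expected. This is also where an informative outlier merges with the disc.

**The amplitude condition.** The function $\bar{\mathbf f}$ stays finite up to time $d$ exactly when $\gamma<1$. We expect this condition, which is weaker than $\vartheta_1<\vartheta_2$, to mark the true range of Theorem 2.3.

**Higher rank.** We used that the variance profile of $A$ has rank one. For a general low-rank $P$, the scalar equation for $\Phi$ would be replaced by a matrix Riccati equation.

**The second eigenvalue.** Corollary 2.4 does not give the limit law of $|\lambda_2|$. That would require tail estimates in about $\sqrt n$ windows simultaneously.
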